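\documentclass[12pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb}
\usepackage[margin=2.7cm]{geometry}

\numberwithin{equation}{subsection}
\theoremstyle{plain}
\newtheorem{proposition}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{corollary}[equation]{Corollary}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\newtheorem{para}[equation]{}

\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\bH}{\mathbb H}
\newcommand{\cV}{\mathcal V}
\newcommand{\cS}{\mathcal S}
\newcommand{\cL}{\mathcal L}
\newcommand{\cF}{\mathcal F}
\newcommand{\fL}{\mathfrak L}
\newcommand{\ft}{\mathfrak t}
\newcommand{\sw}{\mathfrak{sw}}
\newcommand{\bt}{\mathbf t}
\newcommand{\bz}{\mathbf z}
\newcommand{\gr}{\mathrm{gr}}
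\newcommand{\HF}{\mathit{HF}}
\newcommand{\CFL}{\mathit{CFL}}
\newcommand{\HFL}{\widehat{\mathit{HFL}}}

\title{Seiberg--Witten invariants and lattice homology\\
of plumbing graphs with cycles and genera}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
N\'emethi expressed the Seiberg--Witten invariants of a negative definite plumbed rational
homology sphere in two ways: by counting coefficients of a zeta function, and as Euler
characteristics of lattice cohomology. We remove the rational homology sphere assumption.
We define a lattice homology for every connected negative definite plumbing graph, with
arbitrary cycles and genera, and extend both formulae to it. Moreover, we prove that it is
isomorphic to the generically perturbed Heegaard Floer homology in characteristic two,
in each torsion $spin^c$--structure and with its relative grading.
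\end{abstract}

\section{Introduction}

The links of normal surface singularities are the plumbed 3--manifolds $M=M(\Gamma)$ of
connected negative definite graphs $\Gamma$. Write $\cV$ for the set of vertices, and
$e_v$, $g_v$, $\delta_v$ for the Euler number, the genus and the valency of $v$. Then
$b_1(M)=2\sum_v g_v+b_1(\Gamma)$. Let $L\subset L'$ be the lattice of $\Gamma$ and its dual,
with bases $\{E_v\}$ and $\{E_v^*\}$, and let $K$ be the canonical class, see (\ref{ss:graphs}).
The zeta function of $\Gamma$ is the Taylor series
\[
Z(\bt)=\prod_{v\in\cV}(1-\bt^{E_v^*})^{\delta_v+2g_v-2}=\sum_{l'\in L'}p_{l'}\bt^{l'}.
\]

Suppose first that $b_1(M)=0$, so that $\Gamma$ is a tree of spheres. N\'emethi \cite{N2} proved
that if the $E_v^*$--coordinate of $l'$ is at least $-e_v-1$ for all $v$, then
\[
\sum_{l\in L,\ l\not\geq0}p_{l'+l}+\frac{(K+2l')^2+|\cV|}{8}
=eu\big(\bH^*(\Gamma,[K+2l'])\big)=-\sw_{[-l']*\sigma_{can}}(M).
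\]
Here $\bH^*$ is the lattice cohomology of \cite{N1}, $eu$ its normalized Euler characteristic,
and $\sw$ the Seiberg--Witten invariant. The first equality led to further surgery formulae,
see e.g.\ \cite{LNN}. The second was lifted to a spectral sequence by Ozsv\'ath, Stipsicz and
Szab\'o \cite{OSS}, and then by Zemke \cite{Z1} to an isomorphism between lattice homology and
Heegaard Floer homology over $\F=\Z/2$. Borodzik, Liu and Zemke \cite{BLZ} proved the
corresponding theorem for links. These results concern trees of spheres, and Zemke asks in
\cite{Z1} for an extension of lattice homology to more general plumbings.

Our aim is to treat all the remaining singularity links. Call the set $C$ of vertices which
have positive genus or lie on a cycle the \emph{core} of $\Gamma$. It is empty exactly when
$b_1(M)=0$. In (\ref{ss:lattice}) we define a graded lattice homology $\bH_*(\Gamma,[l'])$ over
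$\F$, for every $\Gamma$ and every $[l']\in L'/L$. If the core is empty, it is the usual one.
Otherwise it turns out to be finite dimensional, and $eu$ will denote its ordinary Euler
characteristic.

\begin{thmA}
Assume that $b_1(M)>0$, and that the $E_v^*$--coordinate of $l'\in L'$ is at least
$2g_v-2-e_v$ for every $v$. Then
\[
\sum_{l\in L,\ l\not\geq0}p_{l'+l}=eu\big(\bH_*(\Gamma,[l'])\big)=-\sw_{[-l']*\sigma_{can}}(M).
\]
\end{thmA}

For $b_1(M)>0$ the function $\sw$ is defined up to one overall sign, the choice of a homology
orientation, and the last equality holds for one of the two choices. Thus both formulae of
\cite{N2} persist, and the quadratic term disappears.

The main result identifies the homology itself. For $b_1(M)>0$ the Seiberg--Witten invariant is
the Euler characteristic of a \emph{perturbed} Floer homology. Let $\Lambda$ be the Novikov
field over $\F$, and let $\Lambda_\omega$ be the coefficient system defined by
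$\omega\in H^2(M,\R)$. Denote by $M_v\subset M$ the circle bundle over the punctured surface
belonging to $v$. We call $\omega$ \emph{generic} if $\omega|_{M_v}\neq0$ for every $v\in C$.
This excludes finitely many proper linear subspaces. For $b_1(M)=1$ it just means $\omega\ne0$.

\begin{thmB}
Let $\Gamma$ be any connected negative definite plumbing graph, and let $\omega$ be generic.
For every $l'\in L'$ there is a relatively graded isomorphism
\[
\HF^-\big(M,[-l']*\sigma_{can};\Lambda_\omega\big)\ \cong\ \bH_*(\Gamma,[l'])\otimes_\F\Lambda .
\]
If $b_1(M)>0$, then $U$ acts as zero, and the same formula holds for $\HF^+$.
\end{thmB}

The case $b_1(M)=0$ is Zemke's theorem, and we prove all the other cases. The structures
$[-l']*\sigma_{can}$ are exactly the torsion $spin^c$--structures. In the others the Floer
homology vanishes by the adjunction inequality, since $H_2(M)$ is generated by tori.

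The answer is especially simple when every vertex belongs to the core. Then $Z(\bt)$ is a
polynomial, and its coefficients give the dimensions of the Floer groups:
\[
\dim_\Lambda \HF^-\big(M,[-l']*\sigma_{can};\Lambda_\omega\big)=\sum_{l\in L}|p_{l'+l}|,
\]
see (\ref{cor:core}). For any nonempty core, the Floer homology acquires an additional grading
whose Euler characteristic is $Z(\bt)$ reduced to the variables of the core, see (\ref{cor:count}).

Perturbed Heegaard Floer homology was computed earlier for products of a surface with a circle
by Jabuka and Mark \cite{JM} and by Wu \cite{W}, and for torus bundles by Ai and Peters \cite{AP}.
For the unperturbed $\widehat{\HF}$ of graph manifolds there is an algorithm of Hanselman \cite{H}.
Our method does not determine the unperturbed module $\HF^-(M)$ when $b_1(M)>0$. It gives only
a lower bound for the unperturbed theory, see (\ref{ss:ex}).

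The combinatorial part of the proof, in (\ref{ss:count}), adapts the cube cancellations of
\cite{N2} to the level of chain complexes. The Floer theoretic part uses the link surgery formula
\cite{MO,Z2}. Perturbed Floer homology vanishes in the presence of a sphere on which $\omega$ is
nonzero, a principle exploited in \cite{AP}. This leaves a single link Floer complex in the
surgery formula. We show in (\ref{ss:block}) that the cycles and the genera contribute to it a
complex with a linear differential and finite dimensional homology. By a standard property of
the Bernstein--Gelfand--Gelfand correspondence \cite{BGG}, such a complex is a sum of Koszul
complexes. The remaining trees are covered by \cite{BLZ}. The resulting tensor product formula
has the shape suggested by excision along tori in monopole theory \cite{KM}, although we do not
use excision.

\section{Notations and preliminary results}

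\subsection{Plumbing graphs and their cores}\label{ss:graphs}

As for the graph of a good resolution, all edges are positive, multiple edges are allowed, and
there are no loops. Let $\widetilde X$ be the plumbed 4--manifold. The surfaces $E_v$ form a
basis of $L=H_2(\widetilde X,\Z)$, and $L'=H^2(\widetilde X,\Z)\subset L\otimes\Q$ has the basis
$E_v^*$ with $(E_v^*,E_v)=-1$ and $(E_v^*,E_u)=0$ for $u\ne v$. For $m\in L'$ we write
$m_v=-(m,E_v)$ for its $E_v^*$--coordinate. Put $E_I=\sum_{v\in I}E_v$ and $E=E_\cV$. The class
$K$ is given by $(K+E_v,E_v)=2g_v-2$. The $spin^c$--structure $[-l']*\sigma_{can}$ of $M$ is the
restriction of the one on $\widetilde X$ with first Chern class $-(K+2l')$.

The partial order of $L'$ refers to the coefficients in the basis $\{E_v\}$. The series $Z(\bt)$
is supported on the Lipman cone $\cS'=\{m\in L':m_v\geq0\text{ for all }v\}$. Each $E_v^*$ has
strictly positive coefficients, hence
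\begin{equation}\label{eq:finite}
\{m\in\cS':m\not\geq l'\}\ \text{ is finite for every }l'\in L'.
\end{equation}

Let $N=\cV\setminus C$, and let $L_N\subset L$ be spanned by $\{E_u\}_{u\in N}$. An edge is a
\emph{bridge} if it lies on no cycle. We cut $\Gamma$ into pieces of two kinds.
\begin{itemize}
\item The \emph{trees} $T$ are the components of the graph formed by $\cV$ and the bridges.
We give their vertices genus zero, and write $\delta_v^T$ for the valency in $T$.
\item The \emph{blocks} $B$ are the components of the graph formed by $C$ and the other edges.
Their vertices keep their genera.
\end{itemize}
Each $v\in C$ lies in exactly one tree and one block. The graph whose vertices are the trees and
the blocks, and whose edges are the elements of $C$, is a tree. Set
\[
n_v=2g_v+\delta_v-\delta_v^T .
\]
Then $n_v\geq2$ on $C$ and $n_v=0$ on $N$. If $C\neq\emptyset$, every tree meets $C$.

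\subsection{The lattice homology}\label{ss:lattice}

\begin{para}{\bf The complex of a tree.}
Fix a tree $T$, and identify $a\in\Z^T$ with $\sum_v a_vE_v^*$. Note that $E_u\in\Z^T$ for
$u\in T\cap N$. For $J\subset T$ let $e(J)$ be the number of edges of $T$ with both ends in $J$,
and put
\[
w(a,J)=\max_{J'\subset J}\Big\{\sum_{v\in J'}(a_v+1)-e(J')\Big\}\ \geq 0.
\]
For any negative definite decoration of $T$, this is the weight in the sense of \cite{N2} of the
cube $(K_T+2a,J)$, minus the weight of its initial vertex. Hence the cube formula for the zeta
function, proved in \cite[\S2.3]{N2}, reads
\begin{equation}\label{eq:ZW}
\sum_{a\in\Z^T}\sum_{J\subset T}(-1)^{|J|+1}w(a,J)\,\bz^a=\prod_{v\in T}(1-z_v)^{\delta_v^T-2}.
\end{equation}
We record some immediate properties of $w$. For $u\in J\cap N$ and $v\in J$,
\begin{equation}\label{eq:wrec}
\begin{gathered}
w(a,J)=\max\{\,w(a,J\setminus u),\ a_u+1+w(a+E_u,J\setminus u)\,\},\\
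w(a,J)\leq w(a+E_v^*,J)\leq w(a,J)+1 .
\end{gathered}
\end{equation}
Moreover, if $v\in J$ has $r$ neighbours in $J$ along edges of $T$, then:
\begin{itemize}
\item[(W1)] if $a_v+1\leq0$, the maximum defining $w(a,J)$ is attained at some $J'\not\ni v$;
\item[(W2)] if $a_v+1\geq r$, it is attained at some $J'\ni v$.
\end{itemize}

For $I\subset T\cap N$ write $\bar I=I\cup(T\cap C)$. Let $\cL_T$ be the $\F$--vector space with
basis
\[
\langle a,I,h\rangle,\qquad a\in\Z^T,\quad I\subset T\cap N,\quad h\in\Z,\quad h\geq w(a,\bar I).
\]
Define a differential and, for $v\in T\cap C$, two operators by
\begin{equation}\label{eq:diff}
\begin{gathered}
\partial\langle a,I,h\rangle=\sum_{u\in I}\big(\langle a,I\setminus u,h\rangle
+\langle a+E_u,I\setminus u,h-a_u-1\rangle\big),\\
x_v\langle a,I,h\rangle=\langle a+E_v^*,I,h+1\rangle,\qquad
y_v\langle a,I,h\rangle=\langle a-E_v^*,I,h\rangle .
\end{gathered}
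\end{equation}
These are well defined by (\ref{eq:wrec}). They commute with each other, and $\partial^2=0$.
The operator $U$ which raises $h$ by one equals $x_vy_v$ for every $v\in T\cap C$.
This is the link lattice complex of \cite{BLZ}, with arrow vertices $T\cap C$.
\end{para}

\begin{para}{\bf The complex of $\Gamma$.}
For $v\in C$ let $\Omega_v$ be the exterior algebra over $\F$ on $n_v$ generators
$\xi_v,\eta_v,\theta_{v,1},\dots,\theta_{v,n_v-2}$. With all tensor products over $\F$, set
\[
\cF=\bigotimes_T\cL_T\otimes\bigotimes_{v\in C}\Omega_v,\qquad
\partial_\cF=\sum_T\partial_T+\sum_{v\in C}\Big(x_v\frac{\partial}{\partial\xi_v}
+y_v\frac{\partial}{\partial\eta_v}\Big).
\]
A basis element of $\cF$ consists of $a\in L'$, a subset $I\subset N$, integers $h_T$, and an
exterior monomial $\mu$. Let $d_v(\mu)$ be the number of factors $\xi_v$ and $\theta_{v,i}$ in
$\mu$, minus the number of factors $\eta_v$. Thus $-1\leq d_v(\mu)\leq n_v-1$. The
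\emph{position} and the \emph{degree} of the basis element are
\begin{equation}\label{eq:gr}
\begin{gathered}
m=a+\sum_{v\in C}(1+d_v(\mu))E_v^*,\\
\gr=|I|-2\sum_Th_T-\sum_{v\in C}d_v(\mu)+\frac{(K+2m)^2+|\cV|}{4}.
\end{gathered}
\end{equation}
Its \emph{parity}, used for Euler characteristics, is that of $|I|+|\mu|$, where $|\mu|$ is the
number of factors.

For $u\in N$ one has $(K+2m+2E_u)^2-(K+2m)^2=-8(a_u+1)$. It follows that $\partial_\cF$ lowers
the degree by one. Each of its terms either preserves the position or raises it by some $E_u$
with $u\in N$. So $\cF$ is the direct sum of subcomplexes $\cF_\alpha$, indexed by the class
$\alpha\in L'/L_N$ of the position. Since $h_T\geq0$ and the form is negative definite, $\cF$ is
finite dimensional in each degree.
\end{para}

\begin{definition}
Let $\cF_{[l']}$ be spanned by the basis elements with position in $l'+L$. The \emph{lattice
homology} of $\Gamma$ is
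\[
\bH_*(\Gamma,[l'])=H_*(\cF_{[l']})=\bigoplus_{\alpha\subset l'+L}H_*(\cF_\alpha).
\]
\end{definition}

If $C=\emptyset$, then $\cF=\cL_\Gamma$ is the usual lattice chain complex over $\F$.

\subsection{Some facts about Heegaard Floer homology}\label{ss:floer}

Let $\fL=\bigcup_v\fL_v$ be an oriented link in a closed oriented 3--manifold $Y$, with
rationally null-homologous components. Represent the Poincar\'e dual of $\omega\in H^2(Y,\R)$ by
a real 1--cycle $\zeta$ in the $\alpha$--handlebody of a Heegaard diagram, away from $\fL$.
Twisting by $\Lambda_\omega$ amounts to equipping the torus $\mathbb T_\alpha$ with a rank one
local system. Its holonomy along $\alpha_i$ is $t^{\,\zeta\cdot D_i}$, where $D_i$ is the
compressing disc and $t$ is the Novikov variable.

We write $\CFL(Y,\fL)$ for the resulting link Floer complex \cite{OS3}, summed over the torsion
$spin^c$--structures of $Y$. It is free of finite rank over $\Lambda[x_v,y_v]_v$, where $x_v$
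and $y_v$ record the basepoints $w_v$ and $z_v$. It has a Maslov grading $\gr$ and symmetrically
normalized Alexander gradings $A_v$. The pair $(\gr,A_v)$ is $(-2,-1)$ for $x_v$ and $(0,1)$
for $y_v$. Setting all variables to zero and taking homology gives $\HFL(Y,\fL)$. We use the
following four results.

\begin{para}\label{F1}{\bf Connected sums} (\cite{OS3,Z3}).
The complex of a connected sum of two links is homotopy equivalent to the tensor product of
their complexes over the polynomial ring of the merged component. The gradings add.

Suppose that the complement of a link contains a sphere $\Sigma$ with $\omega(\Sigma)\neq0$.
Then one can split off a summand $S^1\times S^2$, whose complex is the cone of the unit
$1+t^{\omega(\Sigma)}$. Hence the link Floer complex is contractible. This remains true with
additional free basepoints.
\end{para}

\begin{para}\label{F2}{\bf The link surgery formula} (\cite{MO}, and \cite{Z2} for arbitrary $Y$).
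Let $Y'$ be obtained by integral surgery on $\fL$, with 2--handle cobordism $W$, and assume
$b_1(Y')=b_1(Y)$. After completion, the complex $\mathit{CF}^-(Y')$ in the torsion
$spin^c$--structures is homotopy equivalent to a hypercube of complexes. Its initial vertex,
a quotient complex, is $\CFL(Y,\fL)$, on which $U$ acts as $x_vy_v$. The other vertices are
completed sums of copies of the complexes of proper sublinks, one basepoint being kept from each
erased component.

Let $\widehat E_v\in H_2(W,\Q)$ be the core of a handle capped by a rational Seifert surface.
The summands of $\CFL(Y,\fL)$ with fixed $spin^c$--structure and Alexander gradings correspond
to $spin^c$--structures $\ft$ of $W$, through $\ft|_Y$ and
\begin{equation}\label{eq:alex}
2A_v=\langle c_1(\ft),\widehat E_v\rangle+\sum_{v'}\widehat E_{v'}\cdot\widehat E_v .
\end{equation}
The summand of $\ft$ contributes to $\ft|_{Y'}$, and its Maslov grading is shifted by
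$c_1(\ft)^2/4$ plus a constant. The mod 2 gradings agree up to a global shift.

The formula holds with coefficients $\Lambda_\omega$, with the same proof. Indeed, in \cite{Z2}
it is obtained by applying the functor $\mathit{CF}^-(\mathbb T_\alpha,-)$ to an equivalence in
the Fukaya category which involves only the $\beta$--curves, and our local system lives on
$\mathbb T_\alpha$.
\end{para}

\begin{para}\label{F3}{\bf Plumbed links} (\cite{BLZ}).
A tree $T$ meeting $C$ defines a link in $S^3$, with an unknot for each vertex and a clasp for
each edge. Surgery on the components in $T\cap N$ gives a rational homology sphere $Y_T$.
The other components form a link $\fL_T\subset Y_T$. Then $\CFL(Y_T,\fL_T)$ and
$\cL_T\otimes\Lambda$ are homotopy equivalent as graded $A_\infty$--modules over the variables
$x_v,y_v$.

The gradings of $\langle a,I,h\rangle$ are as follows. Let $k_T$ be the restriction of $K+2a$ to
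the lattice of $T\cap N$, and let $\kappa_a$ be the linear form with
$\kappa_a(E_v)=\delta_v^T-2-2a_v$ for $v\in T$. Then the $spin^c$--structure is the restriction
of $k_T$, and
\begin{equation}\label{eq:BLZ}
\gr=|I|-2h+k_T^2/4+\mathrm{const},\qquad 2A_v=\kappa_a(\widehat E_v).
\end{equation}
Here $\widehat E_v$ is the element of $E_v+\sum_{u\in T\cap N}\Q E_u$ orthogonal to $L_N$.
The complexes in \cite{BLZ} are completed. This does not change their homogeneous parts, which
are finite dimensional.
\end{para}

\begin{para}\label{F4}{\bf Euler characteristics.}
If $b_1(Y)>0$ and $\omega\neq0$, then for torsion $\sigma$ the Euler characteristic of
$\HF^+(Y,\sigma;\Lambda_\omega)$ is Turaev's torsion function, up to an overall sign. See
\cite[\S\S5, 10]{OS1}, and \cite{W} for the perturbed theory. The torsion function equals
$\sw_\sigma(Y)$, again up to an overall sign \cite{MT,T}. For $b_1(Y)=1$ and torsion $\sigma$,
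the two chambers give the same value.
\end{para}

\section{The proofs of Theorems A and B}

From now on we assume $C\neq\emptyset$.

\subsection{The lattice homology and the zeta function}\label{ss:count}

Let $\cF(m)$ be spanned by the basis elements of position $m$, equipped with those terms of
$\partial_\cF$ which preserve the position.

\begin{proposition}\label{prop:local}
The homology of $\cF(m)$ is finite dimensional, and its Euler characteristic is $p_m$.
It vanishes unless $m\in\cS'$.
\end{proposition}

\begin{proof}
Leave out the generators $\theta$ for the moment. Then $\cF(m)$ is a tensor product over the
trees. The factor $\cF_T(m)$ of $T$ is a free $\F[U]$--module with a generator for each pair
$(I,\mu)$, where $I\subset T\cap N$ and $\mu$ is a monomial in the $\xi_v,\eta_v$ with
$v\in T\cap C$. The vector $a$ is determined by (\ref{eq:gr}). For any $v\in T\cap C$, the
operator $\xi_vy_v$ is a null-homotopy of $U$. So the homology is finite dimensional.

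The differential preserves $h+j(\mu)$, where $j(\mu)$ counts the factors $\xi$. Truncating at a
large value of this number gives
\[
\chi(\cF_T(m))=-\sum_{I,\mu}(-1)^{|I|+|\mu|}\big(w(a,\bar I)+j(\mu)\big).
\]
The terms $j(\mu)$ cancel in pairs, by adding or removing a fixed $\eta_v$. Furthermore,
\[
\sum_\mu(-1)^{|\mu|}\prod_{v\in T\cap C} z_v^{1+d_v(\mu)}
=(-1)^{|T\cap C|}\prod_{v\in T\cap C}(1-z_v)^2 .
\]
Therefore
\[
\sum_{m\in\Z^T}\chi(\cF_T(m))\,\bz^m=\prod_{v\in T\cap C}(1-z_v)^2\cdot
\sum_a\sum_{J\supset T\cap C}(-1)^{|J|+1}w(a,J)\,\bz^a .
\]
The condition $J\supset T\cap C$ can be dropped. Indeed, if $v\notin J$, then $w(a,J)$ does not
depend on $a_v$, and the corresponding series is annihilated by $1-z_v$. Now apply (\ref{eq:ZW})
and multiply over all $T$. The generators $\theta$ contribute the further factors
$(1-z_v)^{n_v-2}$, $v\in C$. In the end the exponent of $1-z_v$ is
$\delta^T_v-2+n_v=\delta_v+2g_v-2$ for every $v\in\cV$. This proves $\chi(\cF(m))=p_m$.

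Suppose that $m_v<0$. If $v\in N$, then $a_v=m_v\leq-1$. By (W1), the term of the differential
which deletes $v$ from $I$ maps the basis elements with $v\in I$ bijectively to the others.
If $v\in C$, then $a_v=m_v-1-d_v(\mu)\leq-1$. By (W1), the term $y_v\,\partial/\partial\eta_v$
maps the basis elements containing $\eta_v$ bijectively to the others. In both cases $\cF(m)$ is
the cone of an isomorphism.
\end{proof}

Let $\cF_{\geq l'}\subset\cF_{[l']}$ be the subcomplex spanned by the basis elements with
position $m\geq l'$. The hypothesis of Theorem A on $l'$ says that $K+l'\in\cS'$.

\begin{proposition}\label{prop:acyclic}
If $K+l'\in\cS'$, then $\cF_{\geq l'}$ is acyclic.
\end{proposition}

\begin{proof}
Call $q=m+E_{I\cup C}$ the \emph{top} of a basis element. The terms
$\langle a,I\setminus u,h\rangle$ of (\ref{eq:diff}) lower the top, and all other terms of
$\partial_\cF$ preserve it. The resulting filtration is finite in each degree. So it suffices to
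show that the graded piece of $\cF_{\geq l'}$ with a fixed top $q$ is acyclic.

The cycle $D=q-l'$ satisfies $D\geq E_C>0$. Hence $(K+q,D)=(K+l',D)+D^2<0$, and there is a vertex
$v$ in the support of $D$ with $(K+q,E_v)\leq-1$. Consider a basis element with top $q$ and
$v\in I\cup C$. Let $r$ be the number of bridges joining $v$ to $I\cup C$. Every other edge at
$v$ which ends in $I\cup C$ lies on a cycle, and every edge on a cycle has both ends in $C$.
Thus $(K+q,E_v)=n_v-2+r-m_v$, and
\begin{equation}\label{eq:ineq}
m_v-n_v+1\geq r .
\end{equation}

If $v\in N$, this says $a_v+1\geq r$. By (W2) and (\ref{eq:wrec}), the term
\[
\langle a,I,h\rangle\longmapsto\langle a+E_v,I\setminus v,h-a_v-1\rangle
\]
maps the basis elements with top $q$ and $v\in I$ bijectively to those with top $q$ and
$v\notin I$. Since $v$ is in the support of $D$, the source lies in $\cF_{\geq l'}$ if and only
if the target does.

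If $v\in C$, then $a_v=m_v-1-d_v(\mu)\geq m_v-n_v$, so (\ref{eq:ineq}) again gives $a_v+1\geq r$.
By (W2), $w(a+E_v^*,\bar I)=w(a,\bar I)+1$. Hence $x_v\,\partial/\partial\xi_v$ maps the basis
elements containing $\xi_v$ bijectively to the others.

In both cases the graded piece is the cone of an isomorphism.
\end{proof}

\begin{corollary}\label{cor:count}
The space $\bH_*(\Gamma,[l'])$ is finite dimensional. If $K+l'\in\cS'$, it is the homology of
$\cF_{[l']}/\cF_{\geq l'}$, and
\[
eu\big(\bH_*(\Gamma,[l'])\big)=\sum_{l\in L,\ l\not\geq0}p_{l'+l}.
\]
Moreover, $\chi(H_*(\cF_\alpha))=\sum_{m\in\alpha}p_m$ for every $\alpha\in L'/L_N$.
\end{corollary}

\begin{proof}
Each class of $L'/L$ has a representative with $K+l'\in\cS'$. By (\ref{prop:acyclic}) we may
pass to the quotient $\cF_{[l']}/\cF_{\geq l'}$. Filter it by the position. The graded pieces are
the complexes $\cF(l'+l)$ with $l\not\geq0$. By (\ref{prop:local}) and (\ref{eq:finite}), their
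total homology is finite dimensional, with the stated Euler characteristic. The same argument
applies to $\cF_\alpha$. Here $\alpha\cap\cS'$ is finite because, for $v\in C$, the coefficient of
$E_v$ is constant on $\alpha$.
\end{proof}

\subsection{The link Floer complex of a block}\label{ss:block}

\begin{para}\label{handles}{\bf A handle decomposition.}
Give $\bigcup_vE_v$ the following cell structure. The 0--cells are the double points and one
further point on each $E_v$. The 1--cells on $E_v$ are $2g_v$ loops at this point, and
$\delta_v$ arcs joining it to the double points. There is one 2--cell for each $v$. Thickening
the cells gives a handle decomposition of $\widetilde X$. The 2--handles are attached along a
link $\bigcup_{v\in\cV}\fL_v$ in $Y_0=\#^{b_1(M)}S^1\times S^2$, whose components are
null-homologous.

This link is assembled from standard pieces. Each double point contributes a Hopf link in $S^3$.
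Each vertex contributes the connected sum of $g_v$ Borromean knots, which lies in
$\#^{2g_v}S^1\times S^2$. Each arc contributes a 1--handle, through which two different
components are joined by a band.

The belt sphere of a 1--handle belonging to $E_v$ meets only $\fL_v$, in two points. Tubing it
along $\fL_v$ gives a torus in the link complement, homologous in $M$ to the torus over a closed
curve of $E_v$. The curves which occur are the circles around the double points and $2g_v$
curves dual to the loops. The tori over them generate $H_2(M_v,\R)$. Fix a generic $\omega$, and
use its dual cycle $\zeta$, placed in the link complement, to twist all the manifolds below.
Then
\begin{equation}\label{eq:sphere}
\text{for each $v\in C$ there is a belt sphere $\Sigma_v$ meeting only $\fL_v$, with }
\omega(\Sigma_v)\neq0 .
\end{equation}
Such a sphere is non-separating, so it belongs to a 1--handle of the block of $v$.

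Applying the same construction to a block $B$ gives a link $\fL_B$ in a connected sum $Y_B$ of
copies of $S^1\times S^2$.
\end{para}

A multigraded vector space is \emph{thin} if $\gr-\sum_vA_v$ is constant on it.

\begin{lemma}\label{lem:thin}
The space $\HFL(Y_B,\fL_B)$ is thin. Its Poincar\'e polynomial with respect to the Alexander
gradings is $\prod_{v\in B}(z_v^{1/2}+z_v^{-1/2})^{n_v}$.
\end{lemma}

\begin{proof}
We first use untwisted coefficients, and assume that the genera are zero. The Hopf link has a
Heegaard diagram on a sphere, with two curves crossing in four points. Its regions are two
squares and four bigons, and each bigon contains one basepoint. The four generators have Alexander
gradings $(\pm\frac12,\pm\frac12)$ and span a thin space.

Take one such sphere for each edge of $B$. Joining two components through a 1--handle corresponds
to replacing the $z$--basepoint of one and the $w$--basepoint of the other by a tube; see the
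proof of \cite[Theorem 1.1]{OS3}. In this way we get a diagram of $(Y_B,\fL_B)$ whose generators
are the tuples of generators of the spheres.

This diagram is admissible. A periodic domain has equal multiplicities at the two marked points
of each Hopf component. So if it avoids the remaining basepoints, it avoids all the tubes. On
each sphere it is then a multiple of the difference of the two squares.

Consider a bigon whose basepoint was replaced by a tube at the vertex $v$. It extends through
this tube, and through the subsequent tubes of $v$, by adding on each new sphere a disc bounded
by the $\alpha$--curve. Each disc raises the Maslov index by two, and each tube lowers it by two.
The extended domain therefore has index one. It covers exactly one basepoint, which lies on
$\fL_v$ and is of the same type as the original one. Hence all generators lie in one
$spin^c$--structure, necessarily the torsion one, and their relative gradings are those of the
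tensor product of the Hopf complexes. In particular they span a thin space, the differential
vanishes, and the lemma holds in this case.

The Borromean knot is thin, with Poincar\'e polynomial $(z^{1/2}+z^{-1/2})^2$, by
\cite[\S9]{OS2}. Together with (\ref{F1}) this proves the untwisted statement for all genera.

Finally, the twisted and the untwisted complex are both obtained from a finite free complex over
the Laurent polynomial ring $\F[H_2(Y_B)/\ker\omega]$. The first comes from an embedding of this
ring in $\Lambda$, the second from its augmentation. So in each multidegree the twisted homology
is at most as large as the untwisted one. In each Alexander multidegree the latter is
concentrated in a single Maslov degree, and the two Euler characteristics agree. Hence the
dimensions are equal.
\end{proof}

The next lemma is a familiar consequence of the correspondence of \cite{BGG}.

\begin{lemma}\label{lem:BGG}
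Let $P$ be a finite dimensional $\Lambda$--vector space, and let $S=\Lambda[s_1,\dots,s_n]$.
Let $\sum_is_i\phi_i$, with $\phi_i\in\mathrm{End}(P)$, be a differential on $S\otimes P$. If the
complex becomes acyclic after inverting any one of the $s_i$, then $P$ is a free module over the
exterior algebra $\mathcal A$ on $\phi_1,\dots,\phi_n$.
\end{lemma}

\begin{proof}
The differential squares to zero exactly when the $\phi_i$ define an action of
$\mathcal A=\bigotimes_i\Lambda[\phi_i]/(\phi_i^2)$. Resolve $\Lambda$ over $\mathcal A$ by the
tensor product of the periodic resolutions. This identifies the homology of $S\otimes P$ in
polynomial degree $j$ with $\mathrm{Ext}^j_{\mathcal A}(\Lambda,P)$. The homology is a finitely
generated $S$--module annihilated by a power of each $s_i$, so these groups vanish for large $j$.
As $\mathcal A$ is local and Artinian, $P$ has finite injective dimension. As $\mathcal A$ is
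also self-injective, $P$ is free.
\end{proof}

\begin{proposition}\label{prop:block}
Put $S_B=\Lambda[x_v,y_v]_{v\in B}$. Then $\CFL(Y_B,\fL_B)$ is homotopy equivalent over $S_B$ to
\[
\Big(S_B\otimes_\F\bigotimes_{v\in B}\Omega_v,\ \ \sum_{v\in B}\Big(
x_v\frac{\partial}{\partial\xi_v}+y_v\frac{\partial}{\partial\eta_v}\Big)\Big),
\]
where a monomial $\mu$ has the gradings
\begin{equation}\label{eq:blockgr}
\gr=-\sum_{v\in B}d_v(\mu)+\mathrm{const},\qquad 2A_v=n_v-2-2d_v(\mu).
\end{equation}
\end{proposition}

\begin{proof}
After cancelling the constant entries of the differential, the complex takes the form
$S_B\otimes P$ with $P=\HFL(Y_B,\fL_B)$. The differential and all the variables lower
$\gr-\sum_vA_v$ by one. Since $P$ is thin, the differential is linear in the variables.

Inverting $x_v$ or $y_v$ gives a sum of copies of the complex of $\fL_B\setminus\fL_v$ with one
additional basepoint. This is acyclic by (\ref{eq:sphere}) and (\ref{F1}). By (\ref{lem:BGG}),
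$P$ is free over the exterior algebra generated by the coefficients of the differential. These
coefficients are homogeneous, so $P$ has a homogeneous basis over this algebra. Thus our complex
is the Koszul complex of $\{x_v,y_v\}_{v\in B}$ tensored with a multigraded vector space $\Theta$.

The Koszul generators $\xi_v$ and $\eta_v$ have $(\gr,A_v)=(-1,-1)$ and $(1,1)$. They generate a
thin exterior algebra with Poincar\'e polynomial $\prod_v(z_v^{1/2}+z_v^{-1/2})^2$. By
(\ref{lem:thin}), $\Theta$ is thin, with polynomial $\prod_v(z_v^{1/2}+z_v^{-1/2})^{n_v-2}$.
So it is the exterior algebra on the $\theta_{v,i}$, graded as in (\ref{eq:blockgr}).
\end{proof}

\subsection{The identification with the Floer homology}

\begin{para}{\bf The proof of Theorem B.}
Let $Y_1$ be obtained from $Y_0$ by surgery on the components $\fL_u$, $u\in N$. Then $M$ is
obtained from $Y_1$ by surgery on $\fL_C=\bigcup_{v\in C}\fL_v$, and we apply (\ref{F2}) to this
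link. A proper sublink omits some $\fL_v$, so its complement contains the sphere $\Sigma_v$ of
(\ref{eq:sphere}). By (\ref{F1}), every vertex of the hypercube except the initial one is
contractible. Hence $\HF^-(M;\Lambda_\omega)$ is the homology of the completion of
$\CFL(Y_1,\fL_C)$.

By (\ref{handles}), the pair $(Y_1,\fL_C)$ is an iterated connected sum of the pairs
$(Y_T,\fL_T)$ and $(Y_B,\fL_B)$. For each $v\in C$, one merges the component of $v$ in its tree
with the component of $v$ in its block. With $S=\Lambda[x_v,y_v]_{v\in C}$, (\ref{F1}) gives
\[
\CFL(Y_1,\fL_C)\simeq\Big(\bigotimes_T\CFL(Y_T,\fL_T)\Big)\otimes_S
\Big(\bigotimes_B\CFL(Y_B,\fL_B)\Big).
\]
By (\ref{prop:block}), the second factor is a finite sum of Koszul complexes. Tensoring with it
preserves quasi-isomorphisms. By (\ref{F3}) we may therefore replace each $\CFL(Y_T,\fL_T)$ by
$\cL_T\otimes\Lambda$, and the result is exactly $\cF\otimes\Lambda$. Its homology is finite
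dimensional, so the completion has no effect. We obtain
\begin{equation}\label{eq:product}
\HF^-(M;\Lambda_\omega)\ \cong\ H_*(\cF)\otimes\Lambda\ \cong\
\bigotimes_T\HFL(Y_T,\fL_T)\otimes\bigotimes_{v\in C}{\textstyle\bigwedge^*}(\Lambda^{n_v-2}).
\end{equation}

It remains to compare the gradings. Take a basis element of $\cF$ with position $m$, and put
$k=K+2m$. On the lattice of $T\cap N$ the class $k$ restricts to $k_T$. By (\ref{eq:gr}),
\begin{align*}
(k+E,E_u)&=\kappa_a(E_u) &&\text{for } u\in N,\\
(k+E,E_v)&=\kappa_a(E_v)+n_v-2-2d_v(\mu) &&\text{for } v\in C.
\end{align*}
So the Alexander gradings in (\ref{eq:BLZ}) and (\ref{eq:blockgr}) add up to
$(k+E,\widehat E_v)/2$. Also $(E,\widehat E_v)=\sum_{v'\in C}(\widehat E_{v'},\widehat E_v)$,
because $\widehat E_v$ is orthogonal to $L_N$. Comparing with (\ref{eq:alex}), we see that the
basis element belongs to the structure $\ft$ obtained by restricting $k$ from $\widetilde X$ to
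$W$. In particular $c_1(\ft)^2=k^2-\sum_Tk_T^2$. Adding $c_1(\ft)^2/4$ to the Maslov gradings in
(\ref{eq:BLZ}) and (\ref{eq:blockgr}) gives the degree (\ref{eq:gr}), up to a constant.
Likewise, the mod 2 grading is $|I|+|\mu|$, up to a constant.

Thus $\bH_*(\Gamma,[l'])\otimes\Lambda$ is the graded Floer homology in the restriction to $M$ of
the structure with Chern class $K+2l'$. This is the conjugate of $[-l']*\sigma_{can}$.
Conjugation preserves Floer homology if $\omega$ is replaced by $-\omega$, which is also generic.
This gives the stated isomorphism.

Finally, $U=x_vy_v$ is null-homotopic on $\cF$. Hence $\HF^\infty(M;\Lambda_\omega)=0$, and
$\HF^+$ is isomorphic to $\HF^-$ with a shift by one. \qed
\end{para}

\begin{para}{\bf The proof of Theorem A.}
The first equality is (\ref{cor:count}). The second follows from Theorem B, the comparison of
the mod 2 gradings in its proof, and (\ref{F4}). \qed
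\end{para}

\subsection{Consequences and examples}\label{ss:ex}

\begin{corollary}\label{cor:core}
Assume that $C=\cV$ and that $\omega$ is generic. Then
\[
\dim_\Lambda\HF^-\big(M,[-l']*\sigma_{can};\Lambda_\omega\big)=\sum_{l\in L}|p_{l'+l}|.
\]
The sum of these dimensions over all $spin^c$--structures is $4^{\,\sum_vg_v+b_1(\Gamma)-1}$.
\end{corollary}

\begin{proof}
Each $\fL_T$ is an unknot or a connected sum of Hopf links, so the right hand side of
(\ref{eq:product}) is thin. Since $L_N=0$, the classes $\alpha$ are single positions $m$, and
they correspond to the Alexander multidegrees. So the homology at position $m$ lies in one
degree, and by (\ref{cor:count}) its dimension is $|p_m|$. Finally,
$\sum_v(\delta_v+2g_v-2)=2\big(\sum_vg_v+b_1(\Gamma)-1\big)$.
\end{proof}

For a cusp or a simple elliptic singularity one has $Z(\bt)=1$, and the Floer homology is one
dimensional. This agrees with the result of \cite{AP} on torus bundles.

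Next, take two spheres with Euler numbers $-2$ and $-5$ meeting in three points. Then $L'=L$,
$b_1(M)=2$, and $Z(\bt)=(1-\bt^{E_1^*})(1-\bt^{E_2^*})$. By Theorem A the Seiberg--Witten
invariant vanishes, while by (\ref{cor:core}) the perturbed Floer homology has dimension four.

For an arbitrary nonempty core, (\ref{eq:product}) shows that the Euler numbers of the core
vertices do not affect the total dimension. They only distribute the homology among the degrees
and the $spin^c$--structures. Moreover, since $U=0$, the perturbed $\widehat{\HF}$ has twice the
dimension of $\HF^-$. The sem\-i\-continuity used in (\ref{lem:thin}) then gives a bound for the
unperturbed theory:
\[
\dim_\F\widehat{\HF}\big(M,[-l']*\sigma_{can};\F\big)\ \geq\ 2\dim_\F\bH_*(\Gamma,[l']).
\]

\end{document}
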